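# Group factors of finite positive 1-bounded entropy, via matrix liberation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c\in(0,\infty]$ we construct a finitely generated ICC group whose von Neumann algebra has 1-bounded entropy exactly $c$. This settles the question, recorded by Hayes, Jekel and Kunnawalkam Elayavalli, of whether any tracial von Neumann algebra has finite positive 1-bounded entropy. Both the upper and the lower bound come from running a version of Ueda's matrix liberation process from arbitrary microstates.

## 1. Introduction

The 1-bounded entropy $h(M)\in\{-\infty\}\cup[0,\infty]$ of a diffuse tracial von Neumann algebra counts its $N\times N$ matrix approximations up to unitary conjugation, on the exponential scale $N^2$. It comes from Voiculescu's free entropy theory [V] and is implicit in Jung's work [J1]. Hayes [H] defined it and proved that it does not depend on generators. The condition $h(M)<\infty$ is Jung's *strong 1-boundedness*. By contrast, the recent isomorphism of the free group factors [O] shows that free entropy dimension does depend on generators.

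**Previous results.**

* One has $h(M)\le0$ if $M$ is amenable, has property Gamma, has a Cartan subalgebra, or is a tensor product of diffuse algebras. Free group factors have $h=\infty$. See [V, Ge, J1, H].
* Extending work of Jung [J2], Shlyakhtenko [Sh] proved that $h(L\Gamma)<\infty$ for finitely presented sofic groups with $\beta_1^{(2)}(\Gamma)=0$.
* Hayes, Jekel and Kunnawalkam Elayavalli [HJK] proved that $h(M)<\infty$ for property (T) factors. They also proved $h(M^t)=t^{-2}h(M)$ for amplifications of $\mathrm{II}_1$ factors.

These finiteness theorems give no positive lower bound. To my knowledge, the only values of $h$ previously known to occur are $-\infty$, $0$ and $\infty$. Whether some tracial von Neumann algebra has $0<h(M)<\infty$ is stated as open in [HJK, after Proposition 1.2].

**Theorem A.** *Let $c\in(0,\infty]$.*

1. *There is an ICC group $\Gamma$, an increasing union of finitely generated virtually free groups, with $h(L\Gamma)=c$.*
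2. *There is a four-generator ICC group $\widehat\Gamma\supset\Gamma$ with $h(L\widehat\Gamma)=c$.*

*Both groups are sofic, and all their $\ell^2$-Betti numbers vanish.*

Thus $h$ alone distinguishes a continuum of group factors. For $c<\infty$ these factors have trivial fundamental group, by the amplification formula. The case $c=\infty$ shows that "finitely presented" cannot be weakened to "finitely generated" in Shlyakhtenko's theorem. We do not decide whether a property (T) factor can have positive entropy.

**Method.** Ueda [U] takes deterministic matrices with a limit distribution and moves them by unitary Brownian motion. He shows by stochastic calculus that the large $N$ limit of this *matrix liberation process* depends only on the initial limit distribution. The starting point can be any microstate, so the process can be used to measure sets of microstates that have exponentially small volume.

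In time $t$ the process moves a group word of length $\ell$ by at most about $\sqrt{\ell t}$, whereas the Lipschitz bound is $\ell\sqrt t$. Together with a heat kernel estimate, this gives a sharp upper bound for $h$. For the lower bound we run the process from a small set and approximately recover the Brownian increment from the endpoint. In our groups the dimension of the matrix model halves at each stage while word lengths are squared. These two effects balance to a finite positive limit.

Iteration over scales was used for upper bounds in [J2, HJK]. Long words with free prefixes, whose derivative has size $\sqrt\ell$, are also central in [O]. We use no result of [O].

## 2. The groups

Write $\operatorname{tr}$ for the normalized trace and $\|Y\|_2=\operatorname{tr}(Y^*Y)^{1/2}$. Distances and diameters of matrices refer to this norm. A set is *$\varepsilon$-separated* if distinct points are at distance greater than $\varepsilon$. The letter $C$ denotes absolute constants.

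### The entropy of a group algebra

Let $\Gamma$ be a countably infinite group, $E\subset\Gamma$ finite and $\delta>0$. Let $\mathrm{Mic}_N(E,\delta)$ be the set of maps $\sigma:\Gamma\to\mathrm U(N)$ with
$$\|\sigma(gg')-\sigma(g)\sigma(g')\|_2<\delta,\qquad |\operatorname{tr}\sigma(g)-1_{g=e}|<\delta\qquad(g,g'\in E).$$
For finite $F\subset\Gamma$ put $D_F(\sigma,\sigma')=\max_{g\in F}\|\sigma(g)-\sigma'(g)\|_2$. The *orbital distance* is $\inf_{V\in \mathrm U(N)}D_F(V\sigma V^*,\sigma')$. Let $\mathrm{cov}_{F,\varepsilon}$ denote the covering number by orbital balls of radius $\varepsilon$. Then
$$h(L\Gamma)=\sup_{F,\varepsilon}\ \inf_{E,\delta}\ \limsup_{N\to\infty}\frac1{N^2}\log\mathrm{cov}_{F,\varepsilon}\big(\mathrm{Mic}_N(E,\delta)\big).\tag{2.1}$$
This is the orbital description of $h$ in [H, Appendix A], with all group elements as generators. Restricting to unitary microstates changes nothing, by polar decomposition.

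### Construction

Fix integers $\ell_k\ge100$, $k\ge0$, such that for some $k_0$
$$\ell_{k+1}\ge8\ell_k^2\quad(k\ge k_0),\qquad\sum_k2^{-k}\sqrt{\log\ell_k}<\infty.\tag{2.2}$$
Choose a finite group $B_k$ with elements $b_{k,1},\dots,b_{k,\ell_k}$ satisfying no nonempty freely reduced relation of length at most $\ell_k^2$. Such a group exists because free groups are residually finite. Put
$$A_k=\langle a_k,r_k\mid a_k^2=r_k^{\ell_k}=e,\ a_kr_ka_k=r_k^{-1}\rangle\times B_k,$$
$$K_k=A_0\times\dots\times A_{k-1},\qquad J_k=\langle a_0,\dots,a_{k-1}\rangle\cong(\mathbb Z/2)^k,$$
$$G_k=K_k*_{J_k}(J_k\times\langle x_k\rangle),\qquad\langle x_k\rangle\cong\mathbb Z.$$
The group $G_k$ is an HNN extension of a finite group, so it is virtually free. Map $G_k$ to $G_{k+1}$ by the inclusion on $K_k$ and by
$$x_k\longmapsto x_{k+1}\,r_k\,(x_{k+1}b_{k,1})(x_{k+1}b_{k,2})\cdots(x_{k+1}b_{k,\ell_k}).\tag{2.3}$$
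The right side commutes with $J_k$, so this defines a homomorphism.

**Lemma 2.1.** *These homomorphisms are injective, and $\Gamma=\bigcup_kG_k$ is ICC.*

*Proof.* Let $H=\langle A_k,x_{k+1}\mid[x_{k+1},a_k]=e\rangle$. Then
$$G_{k+1}=(K_k\times A_k)*_{J_k\times A_k}(J_k\times H).$$
The right side $y$ of (2.3) lies in $H$ and has nonzero exponent sum in $x_{k+1}$. So $y$ has infinite order and $\langle y\rangle\cap A_k=\{e\}$. The subgroups $K_k$ and $J_k\times\langle y\rangle$ both meet the amalgamated subgroup exactly in $J_k$. The normal form theorem gives injectivity.

Suppose $g\in G_k$, $k\ge1$, has a finite conjugacy class. Put $r=r_0\cdots r_{k-1}$. Then $g$ commutes with $x_k^n$ and $rx_k^nr^{-1}$ for some $n\ge1$. Each of these elements fixes exactly one vertex in the Bass–Serre tree of the amalgam defining $G_k$. Hence $g$ fixes the two edges between these vertices, and $g\in J_k\cap rJ_kr^{-1}=\{e\}$. ∎

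**Theorem 2.2.** *Under (2.2),*
$$h(L\Gamma)=\lim_{k\to\infty}2^{-k-1}\log\ell_k.$$

The limit exists because the sequence is eventually increasing. Any $c\in(0,\infty)$ is obtained from $\ell_k=\max(100,\lceil e^{c2^{k+1}}/32\rceil)$. The value $c=\infty$ is obtained from $\ell_k=\max(100,2^{k2^k})$. Both choices satisfy (2.2).

Sections 3–6 prove Theorem 2.2. For $g\in G_k$, let $|g|_k$ be the least number of letters $x_k^{\pm1}$ in a word for $g$ over $K_k\cup\{x_k^{\pm1}\}$. By (2.3), $|g|_{k+1}\le2\ell_k|g|_k$. Induction and (2.2) give
$$|x_j|_k\le4^{j-k}\ell_k/\ell_j\qquad(k\ge j\ge k_0).\tag{2.4}$$

## 3. The liberation process

Fix $k$. Let $N$ run through an infinite set of multiples of $|K_k|$, and let $K_k$ act on $\mathbb C^N$ by a multiple of its regular representation. We identify its elements with matrices.

The commutant $\mathcal A_k$ of $J_k$ is a sum of $2^k$ blocks $M_n(\mathbb C)$, where $n=N/2^k$. Its complex dimension is
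$$d_k=2^{-k}N^2.$$
Let $\mathbb U_k$ be its unitary group, with Haar probability measure $\nu_k$. Each $X\in\mathbb U_k$ defines a representation $g\mapsto g(X)$ of $G_k$ with $x_k(X)=X$.

A sequence of Borel sets $\Omega_N\subset\mathbb U_k$ is **regular** if
$$\sup_{X\in\Omega_N}|\operatorname{tr}g(X)|\longrightarrow0\qquad\text{for every }g\in G_k\setminus\{e\}.$$

Let $H_t$ be block diagonal, with independent Hermitian Brownian motions in the blocks, normalized by $\mathbb EH_t^2=t$. Define
$$dU_t=i\,dH_t\,U_t-\tfrac12U_t\,dt,\qquad U_0=1,\qquad X_t=U_tX_0,$$
where $X_0\in\mathbb U_k$ is independent of $H$. The pair $(K_k,X_tK_kX_t^*)$ is Ueda's matrix liberation process, taken relative to the common subgroup $J_k$.

**Lemma 3.1.** *Suppose that $X_0$ is Haar distributed, or that it takes values in a regular sequence of sets. Fix $t\ge0$.*

1. *There is a regular sequence $\mathcal R_N$ with $\mathbb P(X_t\in\mathcal R_N)\to1$.*
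2. *For every $g\in G_k$,*
$$\lim_N\mathbb E\|g(X_t)-g(X_0)\|_2^2=2-2e^{-t|g|_k/2}\le t|g|_k.$$

*Proof.* Write $x=x_k$ and $J=J_k$. Take a shortest word $g=c_0x^{\epsilon_1}c_1\cdots x^{\epsilon_s}c_s$ with $c_i\in K_k$. Let $p_i$ be the prefix ending just before the $i$-th letter $x^{\pm1}$ if $\epsilon_i=1$, and just after it if $\epsilon_i=-1$.

For any matrix $Y$,
$$dH\,Y\,dH=\sum_{\alpha\in J}\operatorname{tr}(Y\alpha^{-1})\,\alpha\,dt.$$
Itô's formula therefore gives, with all words evaluated at $X_t$,
$$dg=i\sum_{j}\epsilon_jp_j\,dH\,p_j^{-1}g-\frac s2g\,dt-\sum_{i<j}\sum_{\alpha\in J}\epsilon_i\epsilon_j\operatorname{tr}(p_i^{-1}p_j\alpha^{-1})\,p_i\alpha p_j^{-1}g\,dt.\tag{3.1}$$

For $i<j$, the subword $p_i^{-1}p_j$ does not lie in $J$. If it contains a letter $x^{\pm1}$, this follows from minimality of $s$. Otherwise it is the middle letter of a subword $x^{-1}c_ix$, and minimality applies again. So every element $p_i^{-1}p_j\alpha^{-1}$ in (3.1) is nontrivial.

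Each of these elements is also conjugate to an element of length less than $s$. Indeed, $p_i^{-1}p_j$ contains all $s$ letters only if it has the form $xyx^{-1}$, and $\alpha$ commutes with $x$.

We show by induction on $s$ that $\mathbb E|\operatorname{tr}g(X_t)|\to0$ for every $t$ and every $g\ne e$. For $s=0$ the trace is zero. For $s\ge1$, take the trace of (3.1). The martingale term has quadratic variation at most $s^2|J|t/N^2$. The integral of the last term tends to zero in $L^1$, by induction and bounded convergence. Hence
$$\mathbb E|\operatorname{tr}g(X_t)|\le e^{-st/2}\,\mathbb E|\operatorname{tr}g(X_0)|+o(1).$$
This completes the induction for a regular start. For a Haar start the two expectations are equal, and taking $t=1$ completes it.

Enumerate the nontrivial elements as $g_1,g_2,\dots$ and put $\Delta(X)=\sum_i2^{-i}|\operatorname{tr}g_i(X)|$. The sets $\mathcal R_N=\{\Delta\le(\mathbb E\Delta(X_t))^{1/2}\}$ satisfy (1).

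For (2), multiply (3.1) by $g(X_0)^*$ and take the expected trace. The last term again contributes $o(1)$. Thus $\mathbb E\operatorname{tr}(g(X_t)g(X_0)^*)\to e^{-st/2}$. ∎

We need two volume estimates with constants independent of $k$.

**Lemma 3.2.** *Fix $k$, $\rho>0$ and $0<t\le1$. For all large $N$:*

1. *a Borel subset of $\mathbb U_k$ of diameter at most $\rho$ has measure at most $(C\rho)^{d_k}$;*
2. *the density $q_t$ of $U_t$ with respect to $\nu_k$ satisfies $q_t\le(C/\sqrt t)^{d_k}$.*

*Proof.* (1) Let $G\in\mathcal A_k$ have independent complex Gaussian entries of variance $1/n$. In the polar decomposition $G=U|G|$, the unitary $U$ is Haar distributed and independent of $|G|$. For large $N$, $\mathbb P(\|G\|\le3)\ge1/2$.

If $\|U-1\|_2\le\rho$ and $\|G\|\le3$, then $\|G-G^*\|_2\le6\rho$. Now $G-G^*$ is an isotropic Gaussian vector in real dimension $d_k$, with mean square norm $2$. So the last event has probability at most $(C\rho)^{d_k}$. Translation invariance gives (1).

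(2) It suffices to treat one block $\mathrm U(n)$. The character expansion of the heat kernel gives
$$q_t\le\sum_\mu(\dim\mu)^2e^{-tc_\mu/2},$$
where $\mu$ runs over highest weights and $c_\mu$ is the Casimir eigenvalue. Put $l_i=\mu_i+\frac{n+1}2-i$ and $\xi=n^{-3}\sum l_i^2$. Then
$$c_\mu=n^2\xi-\frac{n^2-1}{12},\qquad\dim\mu=\prod_{i<j}\frac{l_i-l_j}{j-i}.$$
We have $\sum_{i<j}(l_i-l_j)^2\le n^4\xi$ and $\prod_{i<j}(j-i)\ge(n/C)^{n(n-1)/2}$. The arithmetic–geometric mean inequality and $\xi\le(2/t)e^{t\xi/2}$ give
$$(\dim\mu)^2\le(C\xi)^{n(n-1)/2}\le(C/t)^{n^2/2}e^{tn^2\xi/4}.$$
Therefore
$$q_t\le(C/t)^{n^2/2}e^{n^2/24}\Big(\sum_{l\in\frac12\mathbb Z}e^{-tl^2/(4n)}\Big)^n.$$
The last factor is $e^{o(n^2)}$. ∎

**Lemma 3.3.** *Let $T$ be an operator on a complex Hilbert space of dimension $d$. Let $0<\theta\le1$ and $Q=\max(\theta,\min(|T|,1))$. Suppose that all $y,y'$ in a set $\mathcal Y$ satisfy*
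$$\|T(y-y')\|\le9\kappa,\qquad\theta\|y-y'\|\le9\kappa.$$
*Then $\mathcal Y$ is covered by at most $28^{2d}(\det Q)^{-2}$ closed balls of radius $\kappa$.*

*Proof.* We have $Q\le1$ and $Q^2\le T^*T+\theta^2$. Fix $y_0\in\mathcal Y$. The balls of radius $\kappa/2$ around a maximal $\kappa$-separated subset are disjoint. They lie in the ellipsoid $\|Q(y-y_0)\|\le14\kappa$. Compare volumes. ∎

## 4. The upper bound

Fix $j\ge k_0$, a finite set $F\subset G_j$, $0<\varepsilon\le1$, and $k\ge j$. Put
$$t=\frac{\varepsilon^2}{64\big(1+\sum_{g\in F}|g|_k\big)}.$$
Let $P_N\subset\mathbb U_k$ be a regular sequence of nonempty sets that are $\varepsilon$-separated for $D_F$. Start the process at a uniformly chosen point of $P_N$.

By Lemma 3.1 and Markov's inequality, $D_F(X_t,X_0)<\varepsilon/2$ with probability at least $1/2$ for large $N$. The open $\varepsilon/2$-balls around $P_N$ are disjoint, so this probability is at most $|P_N|^{-1}\sup q_t$. Thus
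$$\limsup_NN^{-2}\log|P_N|\le2^{-k-1}\log(C/t).\tag{4.1}$$

We now pass to arbitrary microstates. Choose $E_i\uparrow\Gamma$, $\delta_i\to0$ and $N_i\to\infty$ such that
$$\liminf_iN_i^{-2}\log\mathrm{cov}_{F,2\varepsilon}(\mathrm{Mic}_{N_i}(E_i,\delta_i))$$
is at least the infimum in (2.1) for $(F,2\varepsilon)$. Pad each such microstate $\sigma$ with an identity block of size less than $|K_k|$, so that its dimension becomes a multiple of $|K_k|$. The following approximations are uniform in $\sigma$.

A finite-dimensional tracial algebra has a unique trace-preserving embedding into a matrix ultraproduct, up to conjugacy. So after conjugation, $\sigma\oplus1$ is $o(1)$-close on $K_k$ to our fixed representation. The image of $x_k$ then almost commutes with $J_k$. Averaging over $J_k$ and taking a polar decomposition gives $X_\sigma\in\mathbb U_k$ at distance $o(1)$ from it.

It follows that the conjugated $\sigma(g)\oplus1$ is $o(1)$-close to $g(X_\sigma)$ for each $g\in G_k$. In particular the sets $\{X_\sigma\}$ form a regular sequence. Every unitary in the padded dimension is $o(1)$-close to one of the form $V\oplus1$. Hence a maximal $\varepsilon$-separated subset of $\{X_\sigma\}$ yields an orbital $2\varepsilon$-cover of the original microstates.

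The infimum in (2.1) is therefore at most the right side of (4.1). By (2.4), $|g|_k\le|g|_j\ell_k$ for $g\in F$. Letting $k\to\infty$ gives
$$h(L\Gamma)\le\lim_k2^{-k-1}\log\ell_k.\tag{4.2}$$

## 5. A small-ball estimate for one substitution

Fix $k$ and drop it from the notation $\ell_k,a_k,r_k,b_{k,i},B_k$. Put
$$\eta=\ell^{-1/2},\qquad\lambda=e^{\sqrt{\log\ell}}.$$
Since $\ell\ge100$, we have $\lambda\eta\le1$. For $Z\in\mathbb U_{k+1}$ define
$$w(Z)=Zb_1Zb_2\cdots Zb_\ell\in\mathbb U_{k+1},\qquad\Phi(Z)=Z\,r\,w(Z)=x_k(Z)\in\mathbb U_k.$$
The domain of $\Phi$ has half the dimension of its target. Nevertheless, the next proposition shows that on regular sets $\Phi$ puts little more mass on an $\eta$-ball than Haar measure does.

**Proposition 5.1.** *If $\Omega_N\subset\mathbb U_{k+1}$ is regular and $\operatorname{diam}\Phi(\Omega_N)\le2\eta$, then*
$$\limsup_N\frac1{d_k}\log\nu_{k+1}(\Omega_N)\le\log\eta+C\sqrt{\log\ell}.$$

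In this section write $d=d_{k+1}=d_k/2$, $\nu=\nu_{k+1}$ and $z=x_{k+1}$.

The subgroup generated by $z$, $B$ and $J_{k+1}$ is $\Lambda\times J_{k+1}$, where $\Lambda=\langle z\rangle*B$. The block projections are linear combinations of elements of $J_{k+1}$. So along a regular sequence, the normalized trace of $g(Z)$ *in each block* tends uniformly to $1_{g=e}$, for every $g\in\Lambda$.

Put $p_0=e$ and $p_i=zb_1\cdots zb_i$. The derivative of $w$ is described by the operator
$$T_Z(Y)=\sum_{i=0}^{\ell-1}p_i(Z)\,Y\,p_i(Z)^{-1},\qquad Y\in\mathcal A_{k+1}.$$

**Lemma 5.2.** *Let $Q_Z=\max(\lambda^{-1},\min(\eta|T_Z|,1))$. Along any regular sequence, $\det Q_Z\ge C^{-d}$ for all large $N$, uniformly in $Z$.*

*Proof.* For $g\in\Lambda$, the normalized trace of $\operatorname{Ad}g(Z)$ on $\mathcal A_{k+1}$ is the average of the squared moduli of the normalized block traces of $g(Z)$. It tends to $1_{g=e}$. Hence the normalized trace of $(T_Z^*T_Z)^m$ tends to the number of trivial products
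$$p_{i_1}^{-1}p_{j_1}\cdots p_{i_m}^{-1}p_{j_m}.$$

Suppose $2m\le\ell$. Such a product is a word of length at most $\ell^2$ in the elements $zb_i$. Sending $z$ to $e$ shows that it is trivial only if it is freely trivial. We may therefore count as if $p_1,\dots,p_{\ell-1}$ were free generators. The count is then the number of closed walks of length $2m$ from a vertex of the $\ell$-regular tree. This is the $2m$-th moment of Kesten's measure [K]
$$d\mu(s)=\frac{\ell\sqrt{4(\ell-1)-s^2}}{2\pi(\ell^2-s^2)}\,ds,\qquad|s|\le2\sqrt{\ell-1}.$$

Put $\phi(s)=\log\max(\lambda^{-1},\min(\eta|s|,1))$. The density of $\mu$ is at most $\eta/2$ on $[-\sqrt\ell,\sqrt\ell]$. Thus $\int\phi\,d\mu\ge\int_0^1\log u\,du=-1$.

The function $\phi$ is even and has Lipschitz constant at most $\lambda\eta\le1$. By Jackson's approximation theorem, some even polynomial of degree at most $\ell$ is within $C$ of $\phi$ on $[-\ell,\ell]$. This interval contains all singular values of $T_Z$. Comparing moments gives $d^{-1}\log\det Q_Z\ge-1-2C-o(1)$. ∎

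The next lemma linearizes $w$ at the *endpoint* of the liberation process.

**Lemma 5.3.** *Let $Z_0$ take values in a regular sequence, let $Z_t=U_tZ_0$, and suppose $\ell t\le1$. Then*
$$\limsup_N\mathbb E\big\|w(Z_0)w(Z_t)^{-1}-1-T_{Z_t}(U_t^{-1}-1)\big\|_2^2\le(\ell t)^2.$$

*Proof.* By conditioning and choosing a nearly worst starting point for each $N$, we may assume that $Z_0$ is deterministic. It suffices to work in one block.

Unitary Brownian motion is asymptotically free, in expected moments, from bounded deterministic matrices having a limit distribution ([Bi, Theorem 1]; see also [U, §4.3]). In the limit we obtain a Haar unitary $z_0$, the group algebra of $B$, and a unitary $u$ of trace $\beta=e^{-t/2}$, all three free. Then $z_t=uz_0$ is again a Haar unitary free from $u$ and $B$.

Put $v_i=p_i(z_t)u^{-1}p_i(z_t)^{-1}$. Since the $p_i$ are distinct group elements, the $v_i$ are free. The expression in the lemma becomes
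$$v_0v_1\cdots v_{\ell-1}-1-\sum_i(v_i-1).$$
Write $v_i=\beta+y_i$. Then $y_i$ is centered and $\|y_i\|_2^2=1-\beta^2\le t$. The ordered products $\prod_{i\in I}y_i$ are pairwise orthogonal. We estimate the expansion by degree.

* The constant term is $\beta^\ell-1-\ell(\beta-1)$, of modulus at most $(\ell t)^2/8$.
* The linear terms have total squared norm $(1-\beta^{\ell-1})^2\ell(1-\beta^2)\le(\ell t)^3/4$.
* The remaining terms have total squared norm $\mathbb P(\mathrm{Bin}(\ell,1-\beta^2)\ge2)\le(\ell t)^2/2$.

The squared norms add up to at most $(\ell t)^2$. ∎

Let $v(\rho,\varepsilon)$ be the supremum of $\limsup_Nd^{-1}\log\nu(\Omega_N)$ over regular sequences with
$$\operatorname{diam}\Omega_N\le\rho,\qquad\operatorname{diam}w(\Omega_N)\le\varepsilon.$$
By Lemma 3.2, $v(\rho,\varepsilon)\le\log(C\rho)$.

**Lemma 5.4.** *If $0<\varepsilon\le\lambda^{-2}$, then*
$$v(\rho,\varepsilon)\le v(\rho+8\lambda\varepsilon\eta,\ 9\lambda\varepsilon)-\log\lambda+C.$$

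*Proof.* Let $\Omega=\Omega_N$ be admissible for $v(\rho,\varepsilon)$. We may assume it has positive measure. Put $\kappa=\varepsilon\eta$ and $t=\lambda^2\kappa^2$. Then $\ell t=\lambda^2\varepsilon^2\le\varepsilon\le1$.

Choose $Z$ uniformly in $\Omega$, and put $U=U_t$ and $Z'=UZ$. Let $\mathcal R_N$ be given by Lemma 3.1. Call a pair $(Z,U)$ *good* if $Z\in\Omega$, $Z'\in\mathcal R_N$, and
$$\|U-1\|_2\le4\lambda\kappa,\qquad\|w(Z')-w(Z)\|_2\le4\lambda\varepsilon,$$
$$\big\|w(Z)w(Z')^{-1}-1-T_{Z'}(U^{-1}-1)\big\|_2\le4\varepsilon.\tag{5.1}$$
By Lemmas 3.1 and 5.3, each of the three inequalities fails with probability at most $1/16+o(1)$. So for large $N$ the pair is good with probability at least $1/2$.

Let $\Omega'$ consist of the points $Z'\in\mathcal R_N$ within $4\lambda\kappa$ of $\Omega$ for which $w(Z')$ is within $4\lambda\varepsilon$ of $w(\Omega)$. It contains the endpoints of all good pairs. It is admissible for $v(\rho+8\lambda\varepsilon\eta,9\lambda\varepsilon)$.

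Fix $Z'\in\Omega'$, and let $\mathcal V_{Z'}$ be the set of $V$ for which $(VZ',V^{-1})$ is good. If $V,\widetilde V\in\mathcal V_{Z'}$, then $\lambda^{-1}\|V-\widetilde V\|_2\le8\kappa$. By (5.1) and $\operatorname{diam}w(\Omega)\le\varepsilon$,
$$\|\eta T_{Z'}(V-\widetilde V)\|_2\le9\kappa.$$
By Lemmas 3.3 and 5.2, $\mathcal V_{Z'}$ is covered by $C^d$ balls of radius $\kappa$. Hence $\nu(\mathcal V_{Z'})\le(C\kappa)^d$.

The substitution $(Z,U)\mapsto(UZ,U^{-1})$ preserves $\nu\otimes\nu$. Using the heat kernel bound, we obtain
$$\tfrac12\nu(\Omega)\le(\sup q_t)\int_{\Omega'}\nu(\mathcal V_{Z'})\,d\nu(Z')\le\Big(\frac C{\lambda\kappa}\Big)^d(C\kappa)^d\,\nu(\Omega').$$
Take logarithms and divide by $d$. ∎

**Corollary 5.5.** $v(2\eta,4\eta)\le2\log\eta+C\sqrt{\log\ell}$.

*Proof.* Put $\varepsilon_i=4\eta(9\lambda)^i$, and let $I\ge0$ be the first index with $\varepsilon_I>\lambda^{-2}$. Then
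$$I\le1+\tfrac12\sqrt{\log\ell},\qquad\sum_{i<I}8\lambda\varepsilon_i\le9,\qquad(9\lambda)^{-I}\le4\eta\lambda^2.$$
Apply Lemma 5.4 exactly $I$ times. The first argument of $v$ stays at most $11\eta$. Therefore
$$v(2\eta,4\eta)\le\log(C\eta)-I\log(9\lambda)+CI\le2\log\eta+2\log\lambda+C(I+1).\qquad∎$$

*Proof of Proposition 5.1.* Fix $Z_0\in\Omega_N$. For $Z\in\Omega_N$ put $V=Z_0^{-1}Z$ and $V'=w(Z_0)w(Z)^{-1}$. The diameter hypothesis gives $\|Vr-rV'\|_2\le2\eta$.

Both $V$ and $V'$ commute with $a$. Conjugating by $a$ gives $\|Vr^{-1}-r^{-1}V'\|_2\le2\eta$. Eliminating $V'$, we get
$$\|r^2Vr^{-2}-V\|_2\le4\eta.$$
So Lemma 3.3 applies to $Z_0^{-1}\Omega_N\subset\mathcal A_k$, with $T=\operatorname{Ad}(r^2)-1$ and $\theta=\kappa=\eta$.

Let $m\ge\ell/2$ be the order of $r^2$. The group $J_k\times\langle r\rangle$ acts by a multiple of its regular representation. Hence the eigenvalues of $\operatorname{Ad}(r^2)$ on $\mathcal A_k$ are the $m$-th roots of unity $\zeta$, with equal multiplicities. Use $\min(|\zeta-1|,1)\ge|\zeta-1|/2$ and $\prod_{\zeta\ne1}|\zeta-1|=m$ to obtain
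$$d_k^{-1}\log\det Q\ge m^{-1}\log(m\eta)-\log2\ge-\log2.$$

Thus $\Omega_N$ is covered by $C^{d_k}$ Borel subsets of diameter at most $2\eta$. On each of them $w$ has diameter at most $4\eta$, because
$$\|w(Z)-w(\widetilde Z)\|_2\le\|\Phi(Z)-\Phi(\widetilde Z)\|_2+\|Z-\widetilde Z\|_2.$$
Apply Corollary 5.5 to a subset of largest measure for each $N$, and recall that $d_k=2d$. ∎

## 6. The lower bound

Fix $j\ge k_0$ and write $\eta_k=\ell_k^{-1/2}$. For $k\ge j$, let $u_k(\varepsilon)$ be the supremum of
$$\limsup_NN^{-2}\log\nu_k(\Omega_N)$$
over regular sequences $\Omega_N\subset\mathbb U_k$ with $\operatorname{diam}x_j(\Omega_N)\le\varepsilon$. By Lemma 3.2, $u_j(\varepsilon)\le2^{-j}\log(C\varepsilon)$.

**Lemma 6.1.** *For $k\ge j$,*
$$u_{k+1}(\varepsilon)\le u_k(\varepsilon+2^{j-k}\eta_j)+C2^{-k}\sqrt{\log\ell_k}.$$

*Proof.* Let $\Omega_N\subset\mathbb U_{k+1}$ be nonempty and admissible for $u_{k+1}(\varepsilon)$. Let $P_N$ be a maximal $\eta_k$-separated subset of $\Phi(\Omega_N)$. Since $G_k\to G_{k+1}$ is injective, $P_N$ is regular in $\mathbb U_k$.

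Cover $\Omega_N$ by the preimages of the closed $\eta_k$-balls around $P_N$. Proposition 5.1, applied to the piece of $\Omega_N$ of largest measure, gives for large $N$
$$\nu_{k+1}(\Omega_N)\le|P_N|\,\big(\eta_ke^{C\sqrt{\log\ell_k}}\big)^{d_k}.\tag{6.1}$$

Start the liberation process in $\mathbb U_k$ at a uniformly chosen point of $P_N$, and run it for time $t=\eta_k^2/100$. Use Lemma 3.1, (2.4) and Markov's inequality. For large $N$, with probability at least $1/2$, we have $X_t\in\mathcal R_N$ and
$$\|X_t-X_0\|_2\le0.4\,\eta_k,\qquad\|x_j(X_t)-x_j(X_0)\|_2\le0.4\cdot2^{j-k}\eta_j.$$

Let $\Omega'_N$ be the set of $X\in\mathcal R_N$ for which $x_j(X)$ is within $0.4\cdot2^{j-k}\eta_j$ of $x_j(\Omega_N)$. It is admissible for $u_k(\varepsilon+2^{j-k}\eta_j)$. The balls of radius $0.4\,\eta_k$ around $P_N$ are disjoint. Hence
$$\tfrac12\le|P_N|^{-1}(\sup q_t)\,\nu_k(\Omega'_N)\le|P_N|^{-1}(C/\eta_k)^{d_k}\,\nu_k(\Omega'_N).$$
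Insert this bound on $|P_N|$ into (6.1). The powers of $\eta_k$ cancel, which proves the lemma. ∎

Iterating, and using $\sum_{i\ge j}2^{j-i}=2$, gives
$$u_k(\eta_j)\le-c_j\quad\text{for every }k\ge j,\qquad c_j:=2^{-j-1}\log\ell_j-C\sum_{i\ge j}2^{-i}\sqrt{\log\ell_i}.\tag{6.2}$$

It remains to account for unitary conjugation. Fix $m\ge j$, and put $F=K_m\cup\{x_j\}$ and $\varepsilon=\eta_j/16$. Given $E$ and $\delta$, choose $k\ge m$ with $E\subset G_k$.

By Lemma 3.1 there is a regular sequence $\mathcal R_N\subset\mathbb U_k$ with $\nu_k(\mathcal R_N)\to1$. Extend the corresponding representations of $G_k$ to maps on $\Gamma$ by the value $1$. For large $N$ they belong to $\mathrm{Mic}_N(E,\delta)$.

Suppose $X,X'\in\mathcal R_N$ lie in the same orbital ball of radius $\varepsilon$. Then some unitary $V$ satisfies
$$\|Vg-gV\|_2\le2\varepsilon\quad(g\in K_m),\qquad\|Vx_j(X)V^*-x_j(X')\|_2\le2\varepsilon.$$
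Averaging over $K_m$ shows that $V$ is within $2\varepsilon$ of a contraction in the commutant of $K_m$. This commutant has complex dimension $N^2/|K_m|$. Its contractions therefore contain an $\varepsilon$-net of size at most $(3/\varepsilon)^{2N^2/|K_m|}$. For some $Y$ in that net,
$$\|Yx_j(X)Y^*-x_j(X')\|_2\le8\varepsilon.$$

So the part of $\mathcal R_N$ in one orbital ball is covered by at most $(3/\varepsilon)^{2N^2/|K_m|}$ Borel subsets on which $x_j$ has diameter at most $16\varepsilon=\eta_j$. By (6.2), the largest of all these subsets has measure at most $e^{-(c_j-o(1))N^2}$. Since $\nu_k(\mathcal R_N)\to1$,
$$\limsup_NN^{-2}\log\mathrm{cov}_{F,\varepsilon}(\mathrm{Mic}_N(E,\delta))\ge c_j-\frac{2\log(3/\varepsilon)}{|K_m|}.$$
The right side does not depend on $E$ or $\delta$. Let $m\to\infty$ and then $j\to\infty$. By (2.2),
$$h(L\Gamma)\ge\lim_jc_j=\lim_j2^{-j-1}\log\ell_j.$$
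Together with (4.2), this proves Theorem 2.2 and hence Theorem A(1). ∎

## 7. Finite generation

We enlarge $\Gamma$ by amalgams and HNN extensions over infinite amenable subgroups. The way infinitely many generators are recovered from finitely many is inspired by Dunwoody's inaccessible group [D]. Put $K=\bigcup K_k$ and $J=\bigcup J_k$.

**Step 1.** Let $\Delta_k=\langle a_k,s_k,s_k'\rangle$ be the group generated by the reflections in the sides of an equilateral triangle. It is virtually $\mathbb Z^2$. It contains a nontrivial translation $y_k$ parallel to the mirror of $a_k$, and $y_k$ commutes with $a_k$.

For $k=0,1,\dots$ in turn, amalgamate with $J_k\times\Delta_k$. We identify its subgroup $J_k\times\langle a_k\rangle\times\langle y_k\rangle$ with $J_{k+1}\times\langle x_{k+1}\rangle\subset\Gamma$, sending $y_k$ to $x_{k+1}$. Call the union $\Gamma_1$.

**Step 2.** Since $s_k$ commutes with $J_k$, the formula
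$$\vartheta(\alpha)=(s_0\cdots s_{k-1})\,\alpha\,(s_0\cdots s_{k-1})^{-1},\qquad\alpha\in J_k,$$
defines an injective homomorphism $J\to\Gamma_1$. Define $\vartheta'$ in the same way from the $s'_k$. Adjoin HNN stable letters $u,u'$ implementing $\vartheta,\vartheta'$.

**Step 3.** Let the groups $A_k$ act faithfully on disjoint finite subsets of $\mathbb Z$. This embeds $K$ in the two-generator amenable group $S=\mathrm{Sym}_{\mathrm{fin}}(\mathbb Z)\rtimes\mathbb Z$. Amalgamate with $S$ over $K$, and call the result $\widehat\Gamma$.

**Four generators.** Since $s_ka_ks_k=a_ks_ka_k$,
$$ua_ku^{-1}=(s_0\cdots s_{k-1})\,a_ks_ka_k\,(s_0\cdots s_{k-1})^{-1}.$$
By induction, $\langle K,u\rangle$ contains every $s_k$. Likewise $\langle K,u'\rangle$ contains every $s'_k$. So $\langle S,u,u'\rangle$ contains all $\Delta_k$, hence all $x_{k+1}$, and also $x_0$ by (2.3). It is therefore all of $\widehat\Gamma$.

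**ICC.** An element with finite conjugacy class centralizes a finite-index subgroup of $\Gamma$. That subgroup is nonamenable, so it fixes no edge in any of the Bass–Serre trees used above. Its centralizer therefore does not grow at any step and lies in $\Gamma$. Since $\Gamma$ is ICC, so is $\widehat\Gamma$.

**The entropy does not increase.** Let $M=L\widehat\Gamma$. We use the following properties of the entropy $h(P:M)$ of a diffuse subalgebra $P$ in the presence of $M$. They are due to Hayes [H] and are listed in [HJK, §2.3].

* $h(P:M)\le h(P)$ and $h(M:M)=h(M)$.
* $h(P:M)\le0$ if $P$ is amenable.
* $h(P_1\vee P_2:M)\le h(P_1:M)+h(P_2:M)$ if $P_1\cap P_2$ is diffuse.
* The value on the algebra generated by an increasing sequence is the supremum of the values.
* Adjoining to $P$ unitaries $v$ with $vPv^*\cap P$ diffuse does not change the value.

Steps 1 and 3 are joins with amenable algebras over diffuse intersections. Step 2 is covered by the last property, since $J$ is infinite. Hence $h(L\widehat\Gamma)\le h(L\Gamma)$.

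**The entropy does not decrease.** Let $\mathcal M$ be a tracial ultraproduct of matrix algebras whose sizes tend to infinity. All embeddings below preserve the trace. We use two known facts.

(a) A separable amenable tracial von Neumann algebra embeds in $\mathcal M$, uniquely up to unitary conjugacy. This follows from hyperfiniteness [Co].

(b) Suppose separable subalgebras $P_1,P_2\subset\mathcal M$ contain an amenable subalgebra $Q$. Then there is a unitary $v\in Q'\cap\mathcal M$ such that $P_1$ and $vP_2v^*$ are free with amalgamation over $Q$ ([Po]; see also [BDJ]).

By (a) and (b), an embedding of $LG$ in $\mathcal M$ extends to $L(G*_AW)$ whenever $G$ and $W$ are countable and $W$ is amenable.

It also extends to an HNN extension along an injective homomorphism $\vartheta:A\to G$, with $A\le G$ amenable. Indeed, (a) gives a unitary $u_0$ implementing $\vartheta$. By (a) and (b), there is a unitary $v$ that generates with $LA$ a copy of $L(A\times\mathbb Z)$ free from $W^*(LG,u_0)$ over $LA$. Send the stable letter to $u_0v$.

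A reduced HNN word containing the stable letter becomes a word in $v^{\pm1}$ with coefficients in $W^*(LG,u_0)$. Every coefficient between letters of opposite sign has zero expectation onto $LA$. Split each other coefficient into its expectation, which commutes with $v$, and a centered part. Freeness then shows that the word has trace zero, as required.

Thus every embedding of $L\Gamma$ in $\mathcal M$ extends to $L\widehat\Gamma$.

Fix finite sets $F\subset\Gamma$ and $\widehat E\subset\widehat\Gamma$, and $\varepsilon,\widehat\delta>0$. There are $E,\delta$ such that, for large $N$, every element of $\mathrm{Mic}_N(E,\delta)$ is within $\varepsilon$ on $F$ of an element of $\mathrm{Mic}_N(\widehat E,\widehat\delta)$. Otherwise a sequence of counterexamples would define an embedding with no extension. Consequently
$$\mathrm{cov}_{F,2\varepsilon}(\mathrm{Mic}_N(E,\delta))\le\mathrm{cov}_{F,\varepsilon}(\mathrm{Mic}_N(\widehat E,\widehat\delta)).$$
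By (2.1), $h(L\Gamma)\le h(L\widehat\Gamma)$.

**Soficity and Betti numbers.** The group $\Gamma$ is locally residually finite, hence sofic. Soficity passes to increasing unions, and to amalgams and HNN extensions over amenable subgroups [ES, Pa]. So $\widehat\Gamma$ is sofic.

The virtually free group $G_k$ has $\beta_1^{(2)}(G_k)=2^{-k}-|K_k|^{-1}$, and its other $\ell^2$-Betti numbers vanish. Each $\ell^2$-Betti number of an increasing union is at most the lower limit of those of its terms. Thus all of them vanish for $\Gamma$. They vanish for infinite amenable groups, so the Mayer–Vietoris sequence shows that they vanish for $\widehat\Gamma$ as well. See [Lü] for these facts. This completes the proof of Theorem A. ∎
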